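# Arithmetic Hirzebruch–Mumford proportionality and the height of the moduli space of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g$, we compute exactly all arithmetic Chern numbers of the Hodge bundle on the compactified moduli stack $\overline{\mathcal A}_g$ over $\mathbb Z$, and in particular its arithmetic volume. More generally, we prove the numerical form of the Maillot–Rössler conjecture on semi-abelian schemes for all Dirichlet characters, away from the ramified primes. This also gives the arithmetic volumes of Hilbert–Siegel varieties, and of unitary Shimura varieties of any signature, attached to abelian number fields.

## 1. Introduction

The residue formula of Köhler and Roessler [KR2] computes arithmetic Chern numbers of varieties with a torus action, such as the compact duals of hermitian symmetric domains. In complex geometry, Hirzebruch–Mumford proportionality [Mu] transfers Chern numbers from the compact dual to a Shimura variety. Köhler [Kö] asked for an arithmetic analogue. Köhler, Kramer and Maillot–Rössler conjectured that the answer is given by logarithmic derivatives of $L$-functions; see [MR1, §2].

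### Previous results

* The relative fixed point formula conjectured in [KR2, Appendix] was proved by Tang [Ta], using work of Bismut and Ma. It gives the expected identities for abelian schemes without degenerate fibres (Köhler [Kö], Maillot–Rössler [MR1, MR2]). These give no intersection numbers on a non-compact moduli space.
* The arithmetic volume of $\overline{\mathcal A}_1$ was computed by Bost and by Kühn [Kü]. That of $\overline{\mathcal A}_2$ was computed by Jung and von Pippich [JvP], up to rational multiples of $\log2$ and $\log3$.
* Arithmetic volumes are also known for Shimura curves [KRY, Yu], Hilbert modular surfaces [BBK], orthogonal Shimura varieties over $\mathbb Q$ up to logarithms of primes [Hö], and unitary Shimura varieties of signature $(n-1,1)$ [BH, Gu]. These proofs use special divisors, which are not available on $\mathcal A_g$ for $g\ge3$.
* Feng, Yun and Zhang [FYZ] proved a function field analogue for general groups.

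To my knowledge, the arithmetic volume of $\overline{\mathcal A}_g$ was not known for any $g\ge3$.

### New results

Let $K$ be an abelian number field, and let $M\geq1$ be divisible by the primes ramified in $K$. Let $\mathcal L_M\subset\mathbb C$ be the $\overline{\mathbb Q}$-span of the logarithms of the primes dividing $M$. Thus $\mathcal L_1=0$. A *family* consists of:

* a regular integral scheme $\mathcal X$, projective and flat over $\mathcal O_K[1/M]$, with generic fibre $X$ of dimension $d$, and a normal crossing divisor $D\subset X$;
* a semi-abelian scheme $\mathcal G/\mathcal X$ with an $\mathcal O_K$-action, which is abelian over $X\setminus D$;
* a polarization $\theta$ of the fibre $A$ of $\mathcal G$ at the generic point, of degree invertible in $\mathbb Z[1/M]$, whose Rosati involution is complex conjugation on $K$.

The Hodge bundle $E=\operatorname{Lie}(\mathcal G)^\vee$ splits as $\bigoplus_{\sigma\in\operatorname{Gal}(K/\mathbb Q)}E_\sigma$, where $\mathcal O_K$ acts on $E_\sigma$ through $\sigma$. Give the Lie algebra the metric $h$ for which $\frac i{2\pi}\sum h_{\alpha\bar\beta}\,dz_\alpha\wedge d\bar z_\beta$ represents $\theta$, and give $E$ the dual metric. For a principal polarization in dimension $g$, the resulting metric on $\omega=\det E$ is the Petersson metric $\|s\|^2=(2\pi)^{-g}|\int s\wedge\bar s|$.

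We require the metrics on the $E_\sigma$ to be log-singular along $D$ in the sense of [BKK]. This always holds after an alteration, by pull-back from a toroidal compactification.

View a character $\chi$ of $\operatorname{Gal}(K/\mathbb Q)$ as a primitive Dirichlet character. With $H_m=\sum_{j=1}^m1/j$, put
$$s_{\chi,l}=\sum_\sigma\chi(\sigma)\operatorname{ch}_l(E_\sigma),\qquad
\widehat s_{\chi,l}=\sum_\sigma\chi(\sigma)\widehat{\operatorname{ch}}_l(\overline E_\sigma),\qquad
r(\chi,l)=\frac{L'(\chi,1-l)}{L(\chi,1-l)}+\frac{H_{l-1}}2 .$$

**Theorem A.** *Let $l\ge1$ and $\chi(-1)=(-1)^l$. For every family and every $y\in\widehat{\mathrm{CH}}^{\,d+1-l}(\mathcal X,D)$, with cohomology class $[y]$,*
$$\widehat{\deg}\,(\widehat s_{\chi,l}\cdot y)\equiv-\frac{r(\chi,l)}2\int_{X(\mathbb C)}s_{\chi,l-1}\,[y]\pmod{\mathcal L_M}.$$
*For $K=\mathbb Q$ and $M=1$ this is an exact equality.*

This is the numerical form of [MR1, Conjecture 2.1] for Dirichlet characters. For $\chi=1$ that conjecture contains an extra multiple of $\log2$, which disappears when $2$ is inverted. Theorem A shows that this term must be omitted over $\mathbb Z$.

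Now take $d=g(g+1)/2$. Let $p_j=\sum_{i=1}^gx_i^j$, where the $x_i$ stand for the Chern roots of $E$. For a symmetric polynomial $F$, form Bott's residue sum for the Lagrangian Grassmannian:
$$I(F)=\sum_{\epsilon\in\{\pm1\}^g}\frac{F(\epsilon_1x_1,\dots,\epsilon_gx_g)}{\prod_{i\le j}(\epsilon_ix_i+\epsilon_jx_j)}\ \in\ \mathbb Q[p_2,p_4,\dots,p_{2g}].$$
Put
$$v_g=2^{-g}\prod_{k=1}^g|\zeta(1-2k)|,\qquad r_k=\frac{\zeta'(1-2k)}{\zeta(1-2k)}+\frac{H_{2k-1}}2 .$$

**Theorem B.** *Let $P$ be a symmetric polynomial over $\mathbb Q$, homogeneous of degree $d+1$. Let $e_k(P)$ be the coefficient of the monomial $p_{2k}$ in $I(Pp_{2k-1})$. On the stack $\overline{\mathcal A}_g$ over $\mathbb Z$,*
$$\widehat{\deg}\,\widehat P(\overline E)=-v_g\sum_{k=1}^gk\,e_k(P)\,r_k .$$
*In particular,*
$$\overline\omega^{\,d+1}=-v_g\sum_{k=1}^gm_{g,k}\,r_k,\qquad m_{g,k}=\sum_{j=0}^{k-1}(-1)^j\,\mathrm X^{\rho+2(k-j,1^j)}(c_{2k-1}).$$
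*Here $\rho=(g,g-1,\dots,1)$, the $\mathrm X^\mu$ are the irreducible characters of the symmetric group $\mathfrak S_{d+2k}$, and $c_{2k-1}$ is a $(2k-1)$-cycle.*

Writing $Z=\zeta'/\zeta$, the first cases are:

| $g$ | $(m_{g,k})_k$ | $\overline\omega^{\,d+1}$ |
|---|---|---|
| 1 | $(1)$ | $-\frac1{24}\big(Z(-1)+\frac12\big)$ |
| 2 | $(4,4)$ | $-\frac1{1440}\big(Z(-1)+Z(-3)+\frac{17}{12}\big)$ |
| 3 | $(64,40,64)$ | $-\frac1{362880}\big(8Z(-1)+5Z(-3)+8Z(-5)+\frac{1063}{60}\big)$ |

The first two rows agree with [Kü] and [JvP], whose numbers on the coarse space are twice ours. The second row shows that the coefficients of $\log2$ and $\log3$ in [JvP] vanish. Unitary and Hilbert modular varieties are treated in §8.

We do not prove the Maillot–Rössler identity in the arithmetic Chow group itself. Nor do we treat non-abelian characters, or the contributions of primes ramified in $K$.

### Method

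The difference between the two sides of Theorem A vanishes for abelian schemes (§3). We show that in general it is given by a cohomology class on the compactified moduli space, and that this class can be taken to be supported on the boundary (§§4–5).

The key step is §6. We glue $A$ to a constant abelian variety along its $N$-torsion. This leaves the difference unchanged but divides every boundary multiplicity by $N$. Letting $N\to\infty$ proves the theorem. No analysis of degenerating torsion forms is needed.

## 2. Preliminaries

### 2.1. Log-singular intersection theory

We use the ring $\widehat{\mathrm{CH}}(\mathcal X,D)$ of Burgos, Kramer and Kühn, with $\overline{\mathbb Q}$-coefficients for cycles and complex-valued forms. The degree takes values in $\mathbb C/\mathcal L_M$. By $X(\mathbb C)$ we mean all complex points of the $\mathbb Q$-scheme $X$. We need the following facts [BKK, §§2–5].

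**(F1)** Every class $y$ is the sum of a Gillet–Soulé class and a class $a(\eta)$, with $\eta$ a log-log form. It has an underlying cycle class $z(y)$ and a curvature form $\operatorname{curv}(y)$ representing $[y]$. The kernel of $z$ is the image of $a$, and
$$\operatorname{curv}a(\eta)=dd^c\eta,\qquad a(\eta)\,y=a(\eta\wedge\operatorname{curv}y),\qquad\widehat{\deg}\,a(\eta)=\tfrac12\int\eta .$$

**(F2)** The inclusion of smooth forms into log-log forms is a filtered quasi-isomorphism. Hence if $dd^c\eta=0$, then $a(\eta)=a(\eta_0)$ for a smooth closed form $\eta_0$.

**(F3)** Log-singular bundles have arithmetic Chern characters, which are additive on orthogonal sums. These constructions commute with pull-back by morphisms $f$ with $f^{-1}(D)\subset D'$. Pull-back by an alteration multiplies $\widehat{\deg}$ by its degree.

**(F4)** On a smooth toroidal compactification of a Shimura variety, the $\overline E_\sigma$ are log-singular [BKK, Theorem 5.3].

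For a constant $c\in\mathcal L_M$ we have $a(c)=0$. So rescaling a metric by a constant whose logarithm lies in $\mathcal L_M$ does not change $\widehat{\operatorname{ch}}$.

Fix $\chi$ and $l$ as in Theorem A, and put $q=l-1$. Define the *defect*
$$\delta(A)=\widehat s_{\chi,l}+r(\chi,l)\,a(s_{\chi,l-1}).$$
We must show that $\delta(A)$ is *numerically trivial*, meaning that $\widehat{\deg}(\delta(A)y)=0$ for all $y$. This can be checked after an alteration.

**Lemma 1.** *The defect is additive on products. Suppose that two families on $\mathcal X$ are related by an $\mathcal O_K$-linear isogeny $A\to A'$, of degree invertible in $\mathbb Z[1/M]$, which pulls $\theta'$ back to $N\theta$. Then $\delta(A)=\delta(A')$.*

*Proof.* Additivity follows from (F3). Over a normal base, homomorphisms of generic fibres extend uniquely to semi-abelian schemes [FC, I.2.7]. The isogeny has an inverse up to an integer invertible in $\mathbb Z[1/M]$, so it induces isomorphisms $E'_\sigma\cong E_\sigma$. These rescale the metrics by $N^{\pm1}$, and $\log N\in\mathcal L_M$. ∎

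### 2.2. Moduli spaces and reductions

To prove Theorem A, we may replace $K$ by the fixed field of $\ker\chi$. We also choose an odd prime $p\nmid M$ and replace $M$ by $Mp$. This loses nothing, because for two different choices Baker's theorem gives $\mathcal L_{Mp}\cap\mathcal L_{Mp'}=\mathcal L_M$.

Suppose that $A$ is principally polarized. Let $\mathcal S/\mathcal O_K[1/M]$ be the moduli scheme of principally polarized abelian schemes with compatible $\mathcal O_K$-action and full level $p$ structure, subject to two conditions. The ranks of the $E_\sigma$ are those of $A$, and the polarized Tate modules at the primes dividing $M$ are those of $A$ up to similitude. Put $t=\min_\sigma\operatorname{rk}E_\sigma$. We write $S$ and $\overline S$ for generic fibres.

**(M1)** There is a smooth projective toroidal compactification $\overline{\mathcal S}$ over $\mathcal O_K[1/M]$. It has normal crossing boundary and carries a universal semi-abelian scheme ([FC]; [L1, Theorems 6.4.1.1 and 7.3.3.4]).

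**(M2)** The bundle $\omega$ descends to an ample bundle on the minimal compactification $\mathcal S^*$, which is projective. The boundary of $\mathcal S^*$ has codimension at least $t$ in every fibre [L1, Theorem 7.2.4.1].

**(M3)** The components of $S(\mathbb C)$ are arithmetic quotients attached to symplectic groups if $K$ is real, and to special unitary groups if $K$ is a CM field. The $\mathbb Q$-rank is at least $t-1$. The compact dual $\check D$ is a product of Lagrangian Grassmannians or of Grassmannians. Its cohomology is the ring of polynomials in the Chern classes of the $E_\sigma$, modulo all $s_{\chi',l'}$ with $l'\geq1$ and $\chi'(-1)=(-1)^{l'}$.

**(M4)** A polynomial that vanishes in $H^*(\check D)$ has zero Chern form on $S(\mathbb C)$. On each component of $\overline S(\mathbb C)$, the Chern numbers are a fixed nonzero multiple of those of $\check D$ [Mu].

After a finite extension of the function field, $A$ has a level structure. Take the closure of the graph of the classifying map, and apply de Jong's theorem [dJ, Theorem 8.2]. This gives a regular alteration of $\mathcal X$ that maps to $\overline{\mathcal S}$ and has normal crossing boundary on its generic fibre. The pull-back of the universal object is a family, by (F3) and (F4). By [FC, I.2.7], it agrees with any semi-abelian extension of $A$ already given.

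For an arbitrary polarization, Zarhin's trick gives an $\mathcal O_K$-stable maximal isotropic subgroup of the kernel of the product polarization on $A^8$. The quotient is principally polarized. After an alteration its defect is $8\delta(A)$, by Lemma 1. **So we assume from now on that $\theta$ is principal.**

## 3. Abelian schemes

The result of this section is due to Köhler [Kö] and Maillot–Rössler [MR1, MR2]. We give the calculation because §4 uses it again.

Let $n$ be the conductor of $\chi$ if $\chi\ne1$, and let $n=p$ if $\chi=1$. Then $K\subset\mathbb Q(\zeta_n)$. After a finite étale base change, the base lies over $\mathbb Z[\zeta_n,1/M]$. Put
$$A^\sharp=A\otimes_{\mathcal O_K}\mathbb Z[\zeta_n].$$
This is a power of $A$, since $\mathbb Z[\zeta_n]=\mathcal O_K[\zeta_n]$ is free over $\mathcal O_K$.

Polarize $A^\sharp$ by $\theta$ and the form $\operatorname{Tr}_{\mathbb Q(\zeta_n)/K}(x\bar y)$. The degree of this polarization divides a power of $n$. Multiplication by $\zeta_n$ is a polarized automorphism $\gamma$, whose fixed scheme is finite étale of degree $\nu=\deg(1-\gamma)$. The Hodge bundle of $A^\sharp$ is an orthogonal sum
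$$\overline E^\sharp=\bigoplus_{u\in(\mathbb Z/n)^\times}\overline E_u .$$
Here $\gamma$ acts on $E_u$ by $\zeta_n^u$, and $\overline E_u\cong\overline E_\sigma$, where $\sigma$ is the image of $u$ in $\operatorname{Gal}(K/\mathbb Q)$.

For a primitive $n$-th root of unity $\xi\in\mathbb C$, let $\operatorname{ch}_\xi(V)=\sum_u\xi^u\operatorname{ch}(V_u)$. Put
$$\Phi_\xi=\operatorname{ch}_\xi(\Lambda_{-1}E^\sharp)\operatorname{ch}_\xi(\Lambda_{-1}E^{\sharp\vee}),$$
where $\Lambda_{-1}=\sum(-1)^j\Lambda^j$. Its constant term is $\nu$.

Bismut's additive class $R_\xi$ is given, on a line bundle of weight $u$ and Chern class $x$, by $\widetilde R(\xi^u,x)-\widetilde R(\xi^{-u},-x)$, where
$$\widetilde R(\xi,x)=\sum_{j\ge0}\Big(\partial_s+\frac{H_j}2\Big)\operatorname{Li}_s(\xi)\Big|_{s=-j}\frac{x^j}{j!}.$$

Let $\xi_v=e^{2\pi iv/n}$. Put $F(s)=\tau(\bar\chi)L(\chi,s)$ if $\chi\ne1$, where $\tau$ is the Gauss sum, and $F(s)=(p^{1-s}-1)\zeta(s)$ if $\chi=1$. In both cases $F(1-l)\ne0$. Summing over $v\in(\mathbb Z/n)^\times$, we have
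$$\sum_v\bar\chi(v)\operatorname{Li}_s(\xi_v^u)=\chi(u)F(s).$$
We also have the expansion
$$\log\frac{1-\xi e^x}{1-\xi}=-\sum_{j\ge1}\operatorname{Li}_{1-j}(\xi)\frac{x^j}{j!}.$$
Since $\chi(-1)=(-1)^l$, these give the following identities of characteristic classes, in which a subscript denotes the part of that degree:
$$\sum_v\bar\chi(v)\big[\log(\Phi_{\xi_v}/\nu)\big]_l=-2F(1-l)\,s_{\chi,l},\tag{1}$$
$$\sum_v\bar\chi(v)\big[R_{\xi_v}(E^{\sharp\vee})\big]_{l-1}=-\big(2F'(1-l)+H_{l-1}F(1-l)\big)\,s_{\chi,l-1}.\tag{2}$$

**Proposition 2.** *If $\mathcal G$ is an abelian scheme over all of $\mathcal X$, then $\delta(A)$ is numerically trivial.*

*Proof.* After a finite étale cover, the fixed scheme of $\gamma$ consists of $\nu$ sections, each with conormal bundle $E^\sharp$. Apply the relative fixed point formula ([KR2, Appendix], [Ta]; see [MR2, §6] for its form in arithmetic Chow groups) to the trivial line bundle on $\pi:\mathcal G^\sharp\to\mathcal X$. On the fibres, use the flat metrics given by the polarization. The formula reads
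$$\sum_j(-1)^j\widehat{\operatorname{ch}}_\xi(\overline{R^j\pi_*\mathcal O})-a(T_\xi)=\nu\,\widehat{\operatorname{ch}}_\xi(\Lambda_{-1}\overline E^\sharp)^{-1}\big(1-a(R_\xi(E^{\sharp\vee}))\big).$$

The torsion form $T_\xi$ vanishes, because the automorphism is an isometry of flat tori with isolated fixed points [Kö, Theorem 2.1]. The polarization identifies $\overline{R^j\pi_*\mathcal O}$ with $\Lambda^j\overline E^{\sharp\vee}$, up to rescaling the metric by the volume of a fibre. The logarithm of that volume lies in $\mathcal L_M$. Products of classes $a(\eta)$ with $\eta$ closed vanish, so
$$\log(\widehat\Phi_\xi/\nu)=-a(R_\xi(E^{\sharp\vee})).$$

Now apply (1) and (2). At $s=1-l$, the difference $F'/F-L'/L$ lies in $\mathbb Q\log p\subset\mathcal L_M$. Hence $\delta(A)=0$ on the cover. ∎

## 4. Vanishing in the Chow ring of the compactification

**Proposition 3.** *We have $s_{\chi,l}=0$ in $\mathrm{CH}^l(\overline S)\otimes\overline{\mathbb Q}$.*

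For $\chi=1$, the only case needed for Theorem B, this is the theorem of Esnault and Viehweg [EV]. The following proof covers all $\chi$.

*Proof.* Rational Chow groups inject under field extension and under pull-back by alterations. So we may work on one component of $\overline S_{\mathbb C}$, and we may alter it.

*Step 1: an equivariant model.* The Kuga variety $A^\sharp\to S$ has a projective toroidal compactification $\pi:Y\to\overline S$ such that $\pi$ is toroidal and
$$\Omega^{\log}_{Y/\overline S}\cong\pi^*E^\sharp\tag{3}$$
([Pi, Chapters 6 and 9], [FC, VI.1.1], [L2, Theorem 2.15]). Subdivision preserves (3).

These compactifications are functorial in the cone decomposition. So $\gamma$ extends to $Y$ once we replace the decomposition by the common refinement of its $\gamma$-translates. The isomorphism (3) is equivariant, because it is so on a dense open set.

Take the barycentric subdivision. The rays of a new cone are barycentres of old cones of distinct dimensions. Therefore, at any fixed point of $\gamma$, the automorphism $\gamma$ acts trivially on the local cone.

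By [AK, Propositions 4.4 and 5.1], there is an alteration $V\to\overline S$, with $V$ smooth and projective, with the following property. The normalized main component $Y'$ of $Y\times_{\overline S}V$ is toroidal and equidimensional over $V$, with reduced fibres. The action of $\gamma$ and the isomorphism (3) pass to $Y'$. The local cones of $Y'$ are faces of fibre products of cones of $Y$ and of $V$. So $\gamma$ still acts trivially on the cone at each fixed point.

*Step 2: the fixed locus.* Let $w\in Y'$ be a fixed point, with local cone $\tau$ lying over the cone $\tau_0$ of $V$. Equidimensionality and reducedness mean that $\tau\to\tau_0$ and the map of lattices $N_\tau\to N_{\tau_0}$ are both surjective. Taking residues gives an equivariant surjection
$$\Omega^{\log}_{Y'/V}\big|_w\longrightarrow(N_\tau^\vee/N_{\tau_0}^\vee)\otimes\mathbb C .$$
The automorphism $\gamma$ acts trivially on the target. By (3), it has no eigenvalue $1$ on the source. So the target is zero, and $(\tau,N_\tau)\cong(\tau_0,N_{\tau_0})$.

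Thus $Y'\to V$ is smooth near $w$, with relative cotangent bundle $\pi^*E^\sharp$. It follows that the whole fixed locus is finite étale over $V$, of degree $\nu$, with conormal bundle $\pi^*E^\sharp$.

*Step 3: the Lefschetz formula.* The variety $Y'$ is toroidal, so it has rational singularities. The local monodromies on $V$ are unipotent. By [Ko, Theorem 2.6], $R^j\pi_*\mathcal O_{Y'}$ is therefore $\operatorname{Gr}^0_F$ of the canonical extension of $R^j\pi_*\mathbb C$. This is $\Lambda^jE^{\sharp\vee}$, equivariantly.

By Thomason's concentration theorem [Th], the localized equivariant class of $\mathcal O_{Y'}$ is the direct image of a unique class on the fixed locus. Restricting to the smooth locus of $Y'$ identifies that class as $(\Lambda_{-1}\pi^*E^\sharp)^{-1}$. Push forward to $V$ and apply $\operatorname{ch}_\xi$. Since the fixed locus is étale over $V$, we obtain $\Phi_\xi=\nu$ for every primitive $\xi$. Identity (1) now gives $s_{\chi,l}=0$. ∎

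## 5. The defect is a boundary class

In this section all families are pulled back by morphisms $f:\mathcal X\to\overline{\mathcal S}$ that send the generic point into $S$.

**Proposition 4.** *There is a class $\alpha\in H^{2q}(\overline S(\mathbb C),\mathbb C)$ such that, for all such $f$ and all $y$,*
$$\widehat{\deg}(\delta(A)\,y)\equiv\int_{X(\mathbb C)}f^*\alpha\,[y]\pmod{\mathcal L_M}.$$

*Proof.* Let $\delta$ be the defect of the universal family. By Proposition 3, $z(\delta)=\sum_\ell W_\ell$, where the $W_\ell$ are cycles in the fibres over finitely many primes $\ell\nmid M$. By (F1),
$$\delta=\sum_\ell(W_\ell,0)+a(\eta)$$
for some log-log form $\eta$. The curvature of $\delta$ vanishes by (M3) and (M4), so $dd^c\eta=0$. By (F2) we may take $\eta$ smooth and closed. It contributes $\frac12\int f^*\eta\,[y]$.

Let $z$ be the generic fibre of $f_*z(y)$, a $q$-cycle on $\overline S$. By the projection formula, $W_\ell$ contributes
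$$\deg\big(W_\ell\cdot\operatorname{sp}_\ell z\big)\log\ell,$$
where $\operatorname{sp}_\ell$ denotes specialization. The scheme $\overline{\mathcal S}$ is smooth and proper over $\mathbb Z[1/M]$, so specialization is compatible with cycle classes in étale cohomology. Hence this intersection number depends only on the homology class of $z(\mathbb C)$.

Extend the resulting linear form to all of $H_{2q}(\overline S(\mathbb C),\mathbb Q)$. It is then given by a rational cohomology class $\alpha_\ell$. Take $\alpha=\frac12[\eta]+\sum_\ell\alpha_\ell\log\ell$. ∎

We cannot take limits in $\mathbb C/\mathcal L_M$. We therefore first apply an arbitrary $\overline{\mathbb Q}$-linear map
$$\phi:\mathbb C/\mathcal L_M\to\overline{\mathbb Q}.$$

**Proposition 5.** *There is an integer $t_0$, depending only on $K$ and $l$, with the following property. If $t\ge t_0$, then for each $\phi$ there is a class $\beta\in H^{2q}(\overline S(\mathbb C),\overline{\mathbb Q})$ which restricts to zero on $S(\mathbb C)$ and satisfies*
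$$\phi\big(\widehat{\deg}(\delta(A)\,y)\big)=\int_{X(\mathbb C)}f^*\beta\,[y]\qquad\text{for all $f$ and $y$.}\tag{4}$$

*Proof.* View $\alpha$ in $H^{2q}(\overline S(\mathbb C),\mathbb Q)\otimes\mathbb C$, and put $\beta_0=(1\otimes\phi)\alpha$. Since $[y]$ has algebraic coefficients, (4) holds with $\beta_0$ in place of $\beta$.

We treat each connected component of the scheme $\overline{\mathcal S}$ separately. So assume that it is connected, of relative dimension $e$. The components $\overline S_i$ of $\overline S(\mathbb C)$ are then conjugate under $\operatorname{Aut}(\mathbb C)$.

By Borel's theorem [Bo, Theorem 7.5], the cohomology of an arithmetic subgroup of an almost $\mathbb Q$-simple group is given by invariant forms in a range of degrees that tends to infinity with the $\mathbb Q$-rank. The range does not depend on the subgroup. Choose $t_0\ge2q+2$ so that degree $2q$ lies in this range.

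By (M3), there are polynomials $Q_i$ of degree $q$ in the Chern classes of the $E_\sigma$, with coefficients in $\overline{\mathbb Q}$, such that $\beta_0=Q_i(E)$ on the interior of $\overline S_i$. Define $\beta=\beta_0-Q_i(E)$ on $\overline S_i$, and let $Q$ be the average of the $Q_i$. Chern numbers are invariant under conjugation, so for every $q$-cycle $z$ on the scheme $\overline S$,
$$\int_{z(\mathbb C)}\beta_0=\int_{z(\mathbb C)}\beta+\int_{z(\mathbb C)}Q(E).\tag{5}$$
By (M4), it remains to prove that $Q=0$ in $H^{2q}(\check D)$.

Choose successively $e-2q$ sections of powers of $\omega$ on $\mathcal S^*$. By prime avoidance, we can arrange that each one lowers the dimension of two closed sets: the generic fibre of the current zero locus, and the intersection of that zero locus with the boundary. The boundary has absolute dimension at most $e+1-t$, which is less than $e-2q$. So the final zero locus misses the boundary in every characteristic.

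Its generic fibre is a $2q$-cycle $C$ in $S$, whose class on $\overline S$ is a positive multiple of $c_1(\omega)^{e-2q}$. The closure of each component of $C$ is projective over $\mathbb Z[1/M]$ and carries an abelian scheme. Apply Proposition 2 to regular alterations of these closures, with $y=\widehat{Q'}(\overline E)$, where $Q'$ is any polynomial of degree $q$. We obtain $\int_{C(\mathbb C)}\beta_0\,Q'(E)=0$.

Since $\beta$ vanishes on $C(\mathbb C)$, formula (5) and proportionality (M4) give
$$\int_{\check D}Q\,Q'\,c_1(\omega)^{e-2q}=0\qquad\text{for all }Q'.$$
The bundle $\omega^{-1}$ is ample on $\check D$, and the classes $Q'$ span $H^{2q}(\check D)$. Hard Lefschetz and Poincaré duality give $Q=0$. ∎

## 6. Shrinking the boundary by isogenies

Gluing abelian varieties along torsion is classical; it appears in Zarhin's trick and in the work of Frey and Kani. The limit argument below is modelled on Tate's construction of canonical heights.

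### 6.1. The gluing

Let $\mathfrak d$ be the different of $K$, and put
$$B_0=(K\otimes_{\mathbb Q}\mathbb C)\big/(\mathcal O_K\otimes1+\mathfrak d^{-1}\otimes i).$$
The alternating form $\operatorname{Tr}_{K/\mathbb Q}(x\bar y'-y\bar x')$ on the lattice is, up to sign, a principal polarization compatible with $\mathcal O_K$. Every $E_\sigma$ of $B_0$ has rank one. Moreover, $B_0$ is isogenous to a power of a CM elliptic curve, so it has good reduction everywhere over some number field.

After an alteration, $B_0$ defines a constant family on $\mathcal X$. Its defect is numerically trivial by Proposition 2. By additivity, we may therefore replace $A$ by $A^2\times B_0^{t_0}$. Then $\dim A$ is a multiple of $\dim B_0=[K:\mathbb Q]$. Let $B$ be the power of $B_0$ with $\dim B=\dim A$.

Let $\mathcal S$ be the moduli scheme attached to $A\times B$. It has $t\ge t_0$. After another alteration, $A\times B$ is pulled back by a morphism $f:\mathcal X\to\overline{\mathcal S}$.

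The prime $p$ is odd and unramified in $K$. So self-dual alternating or skew-hermitian lattices over $\mathcal O_K\otimes\mathbb Z_p$ are classified by their rank. Hence, for each power $N$ of $p$, there is an $\mathcal O_K$-linear isomorphism $A[N]\to B[N]$ that inverts the Weil pairing. It is defined over a finite extension of the function field.

Its graph $\Gamma_N$ is maximal isotropic. So $N$ times the product polarization descends to a principal polarization on
$$A_N=(A\times B)/\Gamma_N .$$
The Tate modules of $A_N$ are similar to those of $A\times B$: away from $p$ by the isogeny, and at $p$ by the classification just used. As in §2.2, we obtain a regular alteration $\pi_N:\mathcal X_N\to\mathcal X$ and a classifying morphism
$$f_N:\mathcal X_N\to\overline{\mathcal S}$$
for $A_N$. The target does not depend on $N$.

### 6.2. Boundary multiplicities

For the rest of this section we work over $\mathbb C$. Let $G=2\dim A$. Let $\overline A_{G,p}$ be a smooth projective toroidal compactification of the Siegel variety of level $p$, defined by the same $GL_G(\mathbb Z)$-invariant fan at every cusp.

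The forgetful map $S\to A_{G,p}$ is finite. After blowing up $\overline S$ along its boundary, we may assume that this map extends to $\overline S\to\overline A_{G,p}$, and that the boundary of $\overline S$ has simple normal crossings. Blow up $X$ and $X_N$ accordingly. None of the integrals in (4) changes.

Let $\Delta$ be the pull-back to $\overline S$ of the reduced boundary of $\overline A_{G,p}$. It is an effective divisor whose support is all of $\overline S\setminus S$.

**Lemma 6.** *As divisors on $X_N$,*
$$f_N^*\Delta=\frac1N\,\pi_N^*f^*\Delta .$$

*Proof.* Consider a holomorphic disc in $\overline A_{G,p}$, with coordinate $w$, which meets the boundary at most at its centre. Its period matrix has the form $\frac{\log w}{2\pi i}\,b+O(1)$, with $b$ integral and positive semidefinite.

By the construction of toroidal charts, the boundary has order $\psi(b)$ on the disc. Here $\psi$ is linear on each cone of the fan, and equals $1$ on the primitive generators of its rays in the lattice $p\operatorname{Sym}_G(\mathbb Z)$. The function $\psi$ is homogeneous of degree one and $GL_G(\mathbb Z)$-invariant.

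We describe the class of $b$ intrinsically. Let $T$ be the monodromy on the homology lattice $\Lambda$ of a fibre, and let $W=(T-1)\Lambda_{\mathbb Q}$. For a basis $(w_i)$ of $W\cap\Lambda$, the nondegenerate part of $b$ is determined, with a fixed sign convention, by
$$(T-1)x=\sum_{i,j}b_{ij}\langle x,w_i\rangle w_j .\tag{6}$$

Now take a small disc in $X_N$, transverse to a prime divisor at a general point. The isogeny $A\times B\to A_N$ identifies the two rational homology groups and the two operators $T$. It multiplies the symplectic form by $N$.

Since $B$ is constant, $W\subset H_1(A,\mathbb Q)$. Since $\Gamma_N\cap A=0$, we have
$$H_1(A_N,\mathbb Z)\cap H_1(A,\mathbb Q)=H_1(A,\mathbb Z).$$
So the lattice $W\cap\Lambda$ is the same for $A\times B$ and for $A_N$. By (6), the matrix of $A_N$ is $b/N$, where $b$ is the matrix of $A\times B$. The lemma follows from the homogeneity of $\psi$. ∎

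**Proposition 7.** *Let $\beta\in H^{2q}(\overline S,\mathbb C)$ restrict to zero on $S$, and let $\kappa\in H^{2d-2q}(X,\mathbb C)$. Then*
$$\frac1{\deg\pi_N}\int_{X_N}f_N^*\beta\cdot\pi_N^*\kappa=O(1/N).$$

*Proof.* If $q=0$ then $\beta=0$. So assume $d\ge q\geq1$. By Deligne [De, Corollaire 8.2.8], $\beta$ is a sum of Gysin images of classes $\beta_j\in H^{2q-2}(\Delta_j)$, where the $\Delta_j$ are the components of the boundary.

Fix an ample divisor $J$ on $\overline S$. Fix an ample divisor $H$ on $X$ such that $H-f^*\Delta$ is effective. Represent $\beta_j\boxtimes\kappa$ by a smooth form on the compact manifold $\Delta_j\times X$. The integral of this form over an effective $(d-1)$-cycle is bounded by a fixed constant times the volume of the cycle, that is, its degree with respect to $J+H$.

Apply this to the image of the effective divisor $f_N^*\Delta_j$ under $(f_N,\pi_N)$. With a constant $c$ independent of $N$, we get
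$$\Big|\int_{X_N}f_N^*\beta\cdot\pi_N^*\kappa\Big|\le c\;f_N^*\Delta\cdot(f_N^*J+\pi_N^*H)^{d-1}\le\frac cN\,\pi_N^*H\cdot(f_N^*J+\pi_N^*H)^{d-1}.\tag{7}$$
The second inequality uses Lemma 6 and the fact that $f_N^*J+\pi_N^*H$ is nef.

It remains to bound the last intersection number. Let $\varpi$ be the map from $\overline S$ to the Satake compactification of $A_{G,p}$. It is finite over $A_{G,p}$, and $\omega$ is the pull-back under $\varpi$ of an ample bundle. In particular $\omega$ is nef.

For some $m>0$, the sheaf $\varpi_*\mathcal O(-J)\otimes\omega^m$ is globally generated. So the linear system $|m\omega-J|$ has no base point in $S$. Therefore $f_N^*(m\omega-J)$ is linearly equivalent to an effective divisor for every $N$. The isogeny also gives $f_N^*\omega\cong\pi_N^*f^*\omega$.

In (7), replace $f_N^*J$ by $m\,\pi_N^*f^*\omega$ in one factor at a time. Each replacement adds the intersection of an effective divisor with nef divisors, which is nonnegative. So the right side of (7) is at most
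$$\frac cN\,(\deg\pi_N)\;H\cdot(m\,f^*\omega+H)^{d-1}.\qquad∎$$

## 7. Proof of Theorem A

Keep the notation of §6.1, and fix $y$. The isogeny $A\times B\to A_N$ has $p$-power degree, and $\delta(B)$ is numerically trivial. By Lemma 1,
$$\widehat{\deg}\big(\delta(A_N)\,\pi_N^*y\big)=(\deg\pi_N)\;\widehat{\deg}\big(\delta(A)\,y\big)\quad\text{in }\mathbb C/\mathcal L_M .$$

Fix $\phi$, and let $\beta$ be the class given by Proposition 5. It does not depend on $N$. By (4) and Proposition 7,
$$\phi\big(\widehat{\deg}(\delta(A)\,y)\big)=\frac1{\deg\pi_N}\int_{X_N(\mathbb C)}f_N^*\beta\cdot\pi_N^*[y]=O(1/N).$$
The left side is independent of $N$, so it is zero. This holds for every linear form $\phi$ on $\mathbb C/\mathcal L_M$. Hence $\widehat{\deg}(\delta(A)y)=0$. The auxiliary prime $p$ is removed as explained in §2.2. ∎

## 8. Arithmetic Chern numbers

### Proof of Theorem B

Arithmetic Chern numbers on the Faltings–Chai stack $\overline{\mathcal A}_g$ are defined in the usual way. Choose a family over $\mathbb Z$ with $\mathcal X\to\overline{\mathcal A}_g$ surjective and generically finite, compute on $\mathcal X$, and divide by the degree. Such families exist by Chow's lemma for stacks, [dJ] and (F4). Any two are dominated by a third, so the result depends neither on $\mathcal X$ nor on the fan.

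The cohomology of the Lagrangian Grassmannian is $\mathbb Q[x]^{\mathfrak S_g}/(p_2,\dots,p_{2g})$, and it vanishes in polynomial degrees above $d$. So we can write $P=\sum_{k=1}^gQ_k\,p_{2k}$.

For $F$ of degree $d$, Hirzebruch–Mumford proportionality and Siegel's volume formula give $\int_{\overline{\mathcal A}_g(\mathbb C)}F(E)=v_gI(F)$; see [Mu, vdG]. Since $p_j=j!\operatorname{ch}_j$, Theorem A with $K=\mathbb Q$ and $M=1$ gives
$$\widehat{\deg}\,\widehat P(\overline E)=-v_g\sum_{k=1}^gk\,r_k\,I(Q_k\,p_{2k-1}).$$

The operator $I$ is linear over $\mathbb Q[p_2,\dots,p_{2g}]$. Hence
$$I(Pp_{2k-1})=\sum_jp_{2j}\,I(Q_jp_{2k-1}),$$
where $I(Q_jp_{2k-1})$ has degree $2k-2j$. The coefficient of the monomial $p_{2k}$ is therefore $I(Q_kp_{2k-1})$. This proves the first formula.

For the second, write a Schur polynomial $\mathsf s_\mu$ as a quotient of alternants and sum over the signs. This gives the formula of Pragacz and Ratajski:
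$$I(\mathsf s_\mu)=\begin{cases}\mathsf s_\lambda(x_1^2,\dots,x_g^2)&\text{if }\mu=\rho+2\lambda\text{ for a partition }\lambda,\\0&\text{otherwise.}\end{cases}$$
By Frobenius's formula, $p_1^{d+1}p_{2k-1}=\sum_\mu\mathrm X^\mu(c_{2k-1})\,\mathsf s_\mu$. For $|\lambda|=k\le g$, the coefficient of the $k$-th power sum in $\mathsf s_\lambda$ is $(-1)^j/k$ if $\lambda=(k-j,1^j)$, and zero otherwise. Hence $k\,e_k(p_1^{d+1})=m_{g,k}$. ∎

Up to normalization, the numbers $k\,e_k(P)$ are the eigenweights of [FYZ]. Expressions for eigenweights in terms of symmetric group characters are due to Feng [Fe].

### Unitary and Hilbert–Siegel varieties

By (M3), the same argument applies to the other moduli spaces.

**Corollary C.** *Let $K$ be abelian. Consider a family whose base is generically finite and dominant over a component of a Hilbert–Siegel moduli space ($K$ real), or of a unitary moduli space of any signature ($K$ CM). Every polynomial $P$ of degree $d+1$ in the Chern classes of the $E_\sigma$ can be written as $P=\sum Q_{\chi,l}\,s_{\chi,l}$, summed over pairs with $l\ge1$ and $\chi(-1)=(-1)^l$. Then*
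$$\widehat{\deg}\,\widehat P\equiv-\frac12\sum_{\chi,l}r(\chi,l)\int_{X(\mathbb C)}Q_{\chi,l}\,s_{\chi,l-1}\pmod{\mathcal L_M}.$$
*The integrals are proportional to the corresponding Chern numbers of the compact dual.*

For example, take a Hilbert modular variety of a real abelian field $K$ of degree $d$, and put $x_\sigma=c_1(E_\sigma)$. Modulo the square of the ideal generated by the $x_\sigma^2$, which contributes zero, we have
$$\Big(\sum_\sigma x_\sigma\Big)^{d+1}\equiv(d+1)!\sum_\sigma x_\sigma^2\Big(\frac13\prod_{\tau\ne\sigma}x_\tau+\frac16\sum_{\sigma'}\prod_{\tau\ne\sigma'}x_\tau\Big).$$
Fourier inversion and Corollary C give
$$\overline\omega^{\,d+1}\equiv-(d+1)\Big(\frac13\frac{\zeta_K'(-1)}{\zeta_K(-1)}+\frac d6\frac{\zeta'(-1)}{\zeta(-1)}+\frac d4\Big)\int_{X(\mathbb C)}c_1(\omega)^d\pmod{\mathcal L_M}.$$
This is the formula predicted in [MR1, Proposition 2.2], apart from the normalization of the degree and the $\log2$ term discussed in §1. For $d=2$ it agrees with [BBK].
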